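# Weak ε-Nets for Convex Sets in Fixed Dimension: An Upper Bound with Exponent ⌈d/2⌉ + 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak $\varepsilon$-nets are the standard tool for turning fractional piercing of convex sets into exact piercing. Their optimal size is a long-standing open problem. In dimension $d$, the best published upper bound has exponent $d-1/2-O(1/d)$.

For every fixed $d\ge2$, we prove that every finite point set in $\mathbb R^d$ has a weak $\varepsilon$-net for convex sets of size
$$O_d\bigl(\varepsilon^{-(\lceil d/2\rceil+1)}\log(2/\varepsilon)\bigr).$$
No assumption is made on the spread or precision of the points. The bound improves Rubin's in every dimension $d\ge4$. Its exponent is $3$ in dimension four, $4$ in dimensions five and six, and $5$ in dimensions seven and eight. Each net point is a convex combination of at most $\lceil d/2\rceil+1$ input points, and this number is optimal for even $d$. As consequences, we improve the upper bounds on the Hadwiger–Debrunner numbers and widen the range in which they are known exactly.

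## 1 Introduction

Piercing all large members of a family of ranges with few points is a basic task in discrete geometry. For ranges of bounded VC-dimension, a small random sample suffices [HW87]. Convex sets have unbounded VC-dimension, so the piercing points must in general be placed outside the input set.

Formally, a *weak $\varepsilon$-net* for a finite set $P\subset\mathbb R^d$ is a set that meets $\operatorname{conv}A$ for every $A\subseteq P$ with $|A|\ge\varepsilon|P|$. Let $f_d(\varepsilon)$ be the least size that can be guaranteed for every $P$. Alon, Bárány, Füredi, and Kleitman [ABFK92] proved that $f_d(\varepsilon)$ is finite, which is a key step in the $(p,q)$-theorem of Alon and Kleitman [AK92]. Alon, Kalai, Matoušek, and Meshulam [AKMM02] called its estimation "one of the truly important open problems in combinatorial geometry".

Chazelle, Edelsbrunner, Grigni, Guibas, Sharir, and Welzl [CEG+95] obtained the exponent $d$, up to logarithmic factors. More than two decades later, Rubin [Rub22, Rub26] proved that $f_d(\varepsilon)=O(\varepsilon^{-\rho_d-\gamma})$ for every $\gamma>0$, where
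$$\rho_2=\tfrac32,\qquad \rho_3=2.558,\qquad \rho_4=3.48,\qquad \rho_d=\tfrac12\bigl(d+\sqrt{d^2-2d}\bigr)\quad(d\ge5).$$
All these exponents exceed $d-1$. In this work, we show that about half of the dimension suffices.

### 1.1 Results

**Theorem 1.1** (Weak nets in every fixed dimension; proof in Section 6.3). *For every fixed $d\ge2$ and all $0<\varepsilon\le1$,*
$$f_d(\varepsilon)=O_d\bigl(\varepsilon^{-(\lceil d/2\rceil+1)}\log(2/\varepsilon)\bigr).$$
*The net can be chosen so that each of its points is a convex combination of at most $\lceil d/2\rceil+1$ points of $P$.*

Table 1 compares the exponents. The theorem gives no improvement for $d\le3$, and it does not close the gap to the lower bound. Its proof uses compactness and gives no explicit value for the constant factor.

*Table 1: Exponents of $1/\varepsilon$, ignoring logarithms and arbitrarily small losses.*

| Dimension | Prior work [Rub26] | This work | Lower bound [BBZ26] |
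|---|---|---|---|
| 4 | 3.48 | 3 | 3/2 |
| 5 | 4.437 | 4 | 3/2 |
| 6 | 5.450 | 4 | 3/2 |
| 7 | 6.459 | 5 | 2 |
| 8 | 7.465 | 5 | 2 |
| large $d$ | $d-1/2-O(1/d)$ | $\lceil d/2\rceil+1$ | $\sqrt{d/2}+O(1)$ |

The second assertion of the theorem is optimal for even $d$. If $P$ lies on the moment curve, any $\lfloor d/2\rfloor$ of its points span a face of $\operatorname{conv}P$. A combination of so few points is then removed from the hull by deleting one input point. Hence a net consisting of such combinations has more than $(1-\varepsilon)|P|$ points.

**Consequences for the $(p,q)$-theorem.** Let $\mathrm{HD}_d(p,q)$ be the largest piercing number of a finite family of compact convex sets in $\mathbb R^d$ in which, among any $p$ members, some $q$ have a common point. Keller, Smorodinsky, and Tardos [KST18, Proposition 2.6] proved that $\mathrm{HD}_d(p,q)\le f_d(\beta)$ for some $\beta=\Omega_d(p^{-(q-1)/(q-d)})$. Keller [Kel26, Theorem 2] proved that if $f_d(\varepsilon)=O(\varepsilon^{-s-\gamma})$ for all $\gamma>0$, then $\mathrm{HD}_d(p,q)=p-q+1$ whenever $\eta>0$ is fixed, $p$ is large, and $q\ge p^{1-1/s+\eta}$. Substituting Theorem 1.1 gives the following.

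**Corollary 1.2.** *Let $a=\lceil d/2\rceil+1$ and $p\ge q\ge d+1$. Then $\mathrm{HD}_d(p,q)=O_d(p^{a(q-1)/(q-d)}\log p)$. Moreover, for every $\eta>0$ and all sufficiently large $p$, we have $\mathrm{HD}_d(p,q)=p-q+1$ whenever $q\ge p^{1-1/a+\eta}$.*

### 1.2 Technical Overview

This subsection is informal. Put $k=\lceil d/2\rceil$ and $a=k+1$. If a heavy set $A$ concentrates on a small part of $P$, we recurse into that part. Otherwise, we pierce $\operatorname{conv}A$ by a weighted average of at most $a$ random points of $P$. These points land in suitable portions of $A$ with probability $\Omega(\varepsilon^a)$. The difficulty is that the weights must be chosen without knowing $A$, and their ratios may be arbitrarily large.

#### 1.2.1 Ladders and Hidden Coordinates

By Ramsey's theorem, $A$ contains a sequence of large subsets that resembles a rapidly stretched moment curve in suitable homogeneous coordinates. We call this a ladder. In a weighted sum of points from a ladder, each point can supply two consecutive coordinates. About $(d+1)/2$ points therefore produce a point well inside the hull.

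The correct weights are ratios of ladder coordinates, and these coordinates depend on $A$. Most of them can be approximated by functionals from a bounded list depending only on $P$. A coordinate may be hidden, as happens when $A$ lies extremely close to a hyperplane. One hidden coordinate is harmless, because we can pair it with a suitable neighbor.

#### 1.2.2 Excluding Two Hidden Coordinates

Two hidden coordinates would place $A$ near a flat of codimension two. There are three reasons why this should permit recursion.

- If $P$ is spread in all $d$ dimensions, the flat meets few cells of a polynomial partition.
- If $P$ lies near a variety of dimension at most $k$, a partition of that variety is efficient even against hyperplanes.
- If the flat meets a higher-dimensional variety in codimension one, some hyperplane through the flat is tangent to the variety. Tangency confines that hyperplane to a family with at most $k$ parameters, and we partition the parameter space.

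For arbitrary real point sets, "near" has no fixed metric meaning. We therefore pass to an ultraproduct and measure size by the variation of a functional on an infinitesimal convex cell.

### 1.3 Related Work

**Upper bounds.** Recursion on a concentrated heavy set goes back to [ABFK92, CEG+95]. Matoušek and Wagner [MW04] implemented it with simplicial partitions, and our recursion has the same form. Rubin's improvements [Rub22, Rub26] combine such recursions with one-dimensional nets on selected lines.

**Lower bounds.** Bukh, Matoušek, and Nivasch [BMN11] used stretched grids to prove $f_d(\varepsilon)=\Omega(\varepsilon^{-1}\log^{d-1}(1/\varepsilon))$. Bhore, Browne, and Zheng [BBZ26] recently obtained polynomially superlinear bounds for all $d\ge3$.

**Stretched sequences.** Pór [Pór18] proved that long generic vector sequences contain universal stretched subsequences, following work of Bukh, Loh, and Nivasch [BLN17]. Lemma 6.2 is a weak positive-fraction form of this phenomenon, and we include a short proof.

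**Partitions and limit objects.** We use the partition theorems of Matoušek [Mat92], Guth and Katz [GK15], and Guth [Gut15]. Ultraproducts with Loeb measure [Loe75] are an established tool in extremal combinatorics; see, for example, Hrushovski [Hru12]. The cells introduced in Section 4 are the linear versions of model-theoretic types.

## 2 Preliminaries

Throughout, $d\ge2$ is fixed, and
$$D=d+1,\qquad k=\lceil d/2\rceil,\qquad a=k+1.$$
We identify a point $q\in\mathbb R^d$ with the vector $(1,q)$. A *functional* is a linear form in these $D$ coordinates. We use standard facts on semialgebraic sets and convex subrings of real closed fields [BCR98], including decomposition into cylindrical $C^1$ cells.

### 2.1 Generic Position

A finite point set is *generic* if all its coordinates are algebraically independent over $\mathbb Q$. Comparing transcendence degrees shows that a nonzero real polynomial of degree $r$ vanishes at only $O_{d,r}(1)$ points of a generic set.

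It suffices to prove Theorem 1.1 for generic sets. Indeed, approximate any finite multiset by generic sets and pass to a subsequence along which the nets converge. The limit is a weak net with the required properties.

### 2.2 Partition Theorems

The *cells* of a nonzero polynomial on $\mathbb R^j$ are the components of the complement of its zero set.

**Theorem 2.1** (Polynomial partitions). *Fix $j\ge1$, and let $r\ge1$.*

*(a) [GK15] For any finite multiset of points in $\mathbb R^j$, there is a nonzero polynomial of degree at most $r$ each of whose cells contains an $O(r^{-j})$ fraction of the points.*

*(b) [Gut15] For any finite multiset of hypersurfaces of bounded degree, there is such a polynomial each of whose cells meets an $O(1/r)$ fraction of the hypersurfaces.*

*(c) [BB12] A semialgebraic set of dimension $i$ and bounded complexity meets $O(r^i)$ cells of any polynomial of degree at most $r$.*

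**Theorem 2.2** (Simplicial partitions [Mat92]). *For every $r$, the points of a sufficiently large generic set can be assigned to $O_{d,r}(1)$ full-dimensional polytopes containing them, each with $O_d(1)$ vertices, so that the following holds. The polytopes whose interiors meet any one hyperplane receive at most a $1/r$ fraction of the points.*

## 3 Rules, Tests, and the Basic Dichotomy

The two ways of handling a heavy set are described by the following definitions.

**Definition 3.1** (Rules). A *rule* of length $t\le a$ is a list of pairs of functionals $(\ell_i,\ell_i')$ for $1\le i<t$. Given points $s_1,\dots,s_t$ for which all $\ell_i(s_i)$ and $\ell_i'(s_{i+1})$ are positive, define weights by
$$\lambda_1=1,\qquad \lambda_{i+1}\ell_i'(s_{i+1})=\lambda_i\ell_i(s_i).$$
The output of the rule is $\sum_i\lambda_is_i/\sum_i\lambda_i$.

The rule is *$C$-good* for $A$ if there are polyhedra $Q_1,\dots,Q_t$ such that its output is defined and lies in $\operatorname{conv}A$ throughout $Q_1\times\dots\times Q_t$. Here each $Q_i$ must be defined by at most $5D$ strict or weak linear inequalities and contain at least $|A|/C$ points of $A$.

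**Definition 3.2** (Tests). A *test* for $P$ is a pair $(U,\beta)$ with $U\subseteq P$ and $\beta>0$. Its *cost* is $\bigl(|U|/(\beta|P|)\bigr)^a$. A set $A$ *passes* the test if $|A\cap U|<\beta|A|$.

**Proposition 3.3** (Proof in Section 6.2). *There is a constant $C=C(d)$ with the following property. Every generic set $P$ has a list of at most $C$ rules and a finite family of tests of total cost at most $1/2$ such that, whenever $A\subseteq P$ has at least $C$ points and passes every test, some listed rule is $C$-good for $A$.*

## 4 Types in a Limit Counterexample

Suppose that Proposition 3.3 is false, and let $P_n$ be a counterexample for $C=n$. Let $R$ be a nonprincipal ultrapower of $\mathbb R$, and let $P\subset R^d$ be the ultraproduct of the $P_n$. Write $\mu$ for the Loeb probability measure on $P$. We use *saturation* in its usual form: countably many internal conditions have a common solution if every finite subfamily does.

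Semialgebraic sets have standard complexity and may have arbitrary parameters in $R$. Given a real closed subfield $M\subset R$, the prefix "$M$-" means "defined over $M$". Every nonempty $M$-definable set contains an $M$-point.

### 4.1 Types and Their Regularity

Let $M$ be countable. Only countably many points of $P$ lie on $M$-hypersurfaces, and we ignore them. The *type* of any other point $q$ is the convex cone
$$[q]=\{x\in R^D:\ y(x)y(q)>0\text{ for every nonzero $M$-functional }y\}.$$
For an $M$-subspace $B$ of functionals, define $[q]_B\subset B^*$ in the same way, using only $y\in B$. An *$M$-simplex* is an open simplicial cone defined over $M$. The $M$-simplices containing $q$ form a countable directed family with intersection $[q]$. Saturation therefore gives two facts.

- **(T1)** Every semialgebraic set containing $[q]$ contains an $M$-simplex around $q$.
- **(T2)** The restriction map $[q]\to[q]_B$ is onto.

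A nonzero functional *crosses* $[q]$ if it has a zero there.

**Proposition 4.1** (Proof in Appendix A). *There are a countable real closed field $M\subset R$ and an infinite internal set $A\subseteq P$, with Loeb probability measure $\nu$, satisfying the following.*

*(a) No rule defined over $M$ is $C$-good for $A$ with $C$ standard.*

*(b) Let $\pi=(y_1/y_0,\dots,y_j/y_0)$ for independent $M$-functionals $y_0,\dots,y_j$. Let $Z\subset R^j$ be semialgebraic, with either $\dim Z\le j-2$ or $\dim Z<j\le k$. For $\nu$-almost every $q$, some $M$-definable set contains $\pi(q)$ and avoids $Z$.*

*(c) If the ratios of the coefficients of a nonzero functional have transcendence degree at most $k$ over $M$, then it crosses $[q]$ only for a $\nu$-null set of $q$.*

*(d) Let $B$ be an $M$-subspace, and let $\Phi:R^k\to B^*$ be continuous and $M$-definable. There is an internal map $q\mapsto z_q$ on $P$ such that $\Phi(z_q)\in[q]_B$ whenever the image of $\Phi$ meets $[q]_B$. For every semialgebraic $Y\subseteq R^k$, the set*
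$$\{q:\ z_q\in Y,\ \Phi(z_q)\in[q]_B\}$$
*is $\nu$-null if it is $\mu$-null.*

*(e) Every nonzero functional crosses $[q]$ only for a $\mu$-null set of $q$.*

Fix such $M$ and $A$. From now on, "almost every" refers to $\nu$, and a *positive set* is a subset of $A$ of positive $\nu$-measure. Every positive set contains a positive internal set, on which we take medians and quantiles. We discard countably many null sets without comment. A functional *crosses a set* $S$ if it crosses $[q]$ for almost every $q\in S$.

### 4.2 Small Monomials

A *monomial* is a function $\omega=\theta|y|$, where $\theta\in R_{>0}$ and $y$ is a nonzero $M$-functional. It is *small* for a functional $h$ at $q$ if, for every standard $n$, the ratio $h/\omega$ takes values above $n$ and below $-n$ on $[q]$.

**Lemma 4.2.** *(a) Fix independent $M$-functionals $y,y'$ and finitely many numbers in $R$. For almost every $q$, the values of $y'/y$ on $[q]$ lie in an open interval with endpoints in $M$ that avoids these numbers.*

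*(b) Fix $h$ and $\omega$. For almost every $q$ whose type is crossed by $h$, either $\omega$ is small for $h$ at $q$, or $h/\omega$ is infinitesimal throughout $[q]$.*

*Proof.* Part (a) is Proposition 4.1(b) with $j=1$. To make the interval bounded, add to the list an upper and a lower bound for the values of $y'/y$ on $P$.

For (b), suppose by symmetry that $h+n\omega>0$ on $[q]$ for some standard $n$. This function is linear on $[q]$. By (T1), it is a nonnegative combination of the facet functionals of an $M$-simplex, and hence a sum of monomials. Only countably many monomials arise in this way. Compare each of them with every rational multiple of $\omega$, using (a). Its ratio to $\omega$ is either infinite throughout $[q]$ or has constant standard part there. The sum of these ratios equals $n$ at a zero of $h$. Thus $h/\omega$ is infinitesimal throughout $[q]$. ∎

By (a), an inequality between two fixed monomials extends from $q$ to $[q]$ for almost every $q$. Consequently, almost everywhere:

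- **(T3)** If $\omega$ is small for $h$ at $q$, and $|h-g|\le n\omega$ on $[q]$ for a standard $n$, then $g$ crosses $[q]$. Any fixed monomial is small for $g$ at $q$ exactly when it is small for $h$.

## 5 Pencils of Crossing Hyperplanes

A *pencil* is a two-dimensional $R$-space of functionals. This section proves the two statements that exclude a second hidden coordinate.

**Proposition 5.1** (Proof in Section 5.3). *There is no pencil all of whose nonzero members cross the same positive set.*

**Proposition 5.2** (Proof in Section 5.4). *There are no positive sets $S_1,S_2$ and nonzero functionals $h_1,h_2$ such that, for $i=1,2$, both $h_{3-i}$ and $h_1+h_2$ cross $S_i$, while $h_i$ crosses no type in $S_i$.*

### 5.1 Blocks and Their Rings

A *proxy* for $h$ on $S$ is a functional $h-\sum_i\theta_iy_i$, where the sum is finite and each monomial $|\theta_iy_i|$ is small for $h$ almost everywhere on $S$. By (T3), a proxy of a proxy is again a proxy.

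Suppose that $h$ crosses a positive set $S_0$ and lies in an $M$-subspace $B_0$, by default the whole space. Choose an $M$-subspace $B\subseteq B_0$ of least dimension that contains a proxy $g$ for $h$ on some positive $S\subseteq S_0$. We call $(S,B,g)$ a *block* of $h$. For a nonzero $M$-functional $y\in B$, put
$$I_y=\{\theta\in R:\ |\theta|<|g(o)|\text{ for every $M$-point $o$ with }y(o)=1\}.$$

For a convex subring $\mathcal O\subseteq R$, write $\mathcal O^\times$ for its units and $\mathfrak m$ for its maximal ideal. We call $h$ *$\mathcal O$-stable* on $S$ if, for every monomial $\omega$ and positive $t\in\mathcal O$, the monomial $t\omega$ is small for $h$ at almost every $q\in S$ at which $\omega$ is small.

**Lemma 5.3** (Blocks). *Every block has the following properties.*

*(a) $\dim B\ge k+2$.*

*(b) For $\theta>0$, the monomial $\theta|y|$ is small for $h$ almost everywhere on $S$ if $\theta\in I_y$, and almost nowhere otherwise. The set $I_y$ is a nonzero proper convex subgroup of $R$.*

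*(c) The ring $\mathcal O=\{t:tI_y\subseteq I_y\}$ does not depend on $y$. For nonzero $M$-functionals $y,y'\in B$, there is $\kappa\in M_{>0}$ such that, for almost every $q\in S$, the values of $|y'/y|$ on $[q]$ lie between two positive elements of $M\cap\kappa\mathcal O^\times$.*

*(d) The functional $h$ is $\mathcal O$-stable on $S$.*

*Proof.* Part (a) follows from Proposition 4.1(c), since $g$ crosses $S$.

For (b), let $o$ be an $M$-point with $y(o)=1$. If $g(o)=0$, or if $|g(o)||y|$ is small on a positive subset of $S$, then $g-g(o)y$ is a proxy in the smaller space $B\cap o^\perp$. This contradicts minimality. Conversely, suppose that $\theta|y|$ fails to be small on a positive subset. Lemma 4.2(b) and (T1) give an $M$-simplex on which $|g|<\theta|y|$, so $\theta\notin I_y$. Smallness is preserved by doubling, so $I_y$ is a group. It is nonzero by saturation.

For (c), assume that $y,y'$ are independent, the other case being immediate. Call $t$ *central* if each of the inequalities $|y'/y|\le t$ and $|y'/y|\ge t$ holds on a positive subset of $S$. By (b), every central $t$ satisfies $I_y=tI_{y'}$. Hence the rings agree, and the ratio of any two central numbers is a unit. The level sets of $|y'/y|$ in $P$ are finite, so almost every value lies strictly between two central quantiles of rational order. Now apply Lemma 4.2(a).

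For (d), suppose that $\omega$ is small and $t\omega$ is not on a positive subset, where $t\in\mathcal O$. Let $\theta$ be a median of $\omega/|y|$ there. On one half, $\theta|y|\le\omega$, so $\theta\in I_y$. On the other half, $t\omega\le t\theta|y|$, and $t\theta|y|$ is small. This is a contradiction. ∎

### 5.2 Algebraically Independent Coordinates

We strengthen Lemma 5.3(a) from linear dimension to algebraic dimension.

**Lemma 5.4.** *Suppose that a member of an $M$-subspace $B_0$ crosses a positive set $S_0$. Then no $M$-definable set $X\subseteq B_0^*$ of dimension at most $k$ meets $[q]_{B_0}$ for all $q\in S_0$.*

*Proof.* Decomposing $X$ into cells and shrinking $S_0$, we may assume that $X$ is the image of a continuous $M$-definable map $\Phi$ on $R^k$. Take $z_q$ from Proposition 4.1(d). Choose a block $(S,B,g)$ of the crossing functional inside $S_0$ and $B_0$, and a nonzero $M$-functional $y\in B$.

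By Lemmas 4.2(b) and 5.3(b), a median of $|g/y|(\Phi(z_q))$ over $S$ belongs to $I_y$. Choose a larger $\theta\in I_y$. The set of $q$ for which $\Phi(z_q)$ lies in $[q]_{B_0}$ and satisfies $|g|<\theta|y|$ has positive $\nu$-measure, and hence positive $\mu$-measure. By Proposition 4.1(e), it contains a point $q$ whose type is crossed by neither $g+\theta y$ nor $g-\theta y$. Thus $|g|<\theta|y|$ throughout $[q]$. By (T1), this inequality holds at an $M$-point, contradicting $\theta\in I_y$. ∎

A *fat cube* is an axis-parallel cube with vertices in $(M\cap\mathcal O)^k$ and side length in $\mathcal O^\times$.

**Lemma 5.5.** *Let $(S,B,g)$ be a block with ring $\mathcal O$. After shrinking $S$ to a positive subset, there are independent $M$-functionals $y_0,u_1,\dots,u_k\in B$, with $y_0>0$ on $S$, such that the following hold in the chart $y_0=1$ for every $q\in S$.*

*(a) The map $u=(u_1,\dots,u_k)$ is bounded on $[q]$ by an element of $M\cap\mathcal O$.*

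*(b) Every $M$-definable subset of $R^k$ containing $u(q)$ contains a fat cube.*

*Proof.* Choose any nonzero $M$-functional $y_0\in B$, fix its sign, and rescale points so that $y_0=1$. By Lemma 5.3(c), each nonzero $M$-functional in $B$ has a *size* in $M_{>0}$ that equals its absolute value at almost every $q\in S$, up to a unit.

Choose a maximal list $w=(w_0,\dots,w_m)$ of $M$-functionals in $B$, with $w_0=y_0$, such that
$$|c\cdot w(q)|\in\|c\|_\infty\mathcal O^\times\qquad(0\ne c\in M^{m+1}).\tag{5.1}$$
Let $W$ be its span.

*A crossing functional with at most one more coordinate.* If $W=B$, put $B_0=W$, which contains $g$. Otherwise, take an $M$-functional $y\in B\setminus W$ and put $B_0=W+Ry$. For $c\in M^{m+1}$, let $\delta(c)$ be the size of $y-c\cdot w$. No $\delta(c)$ is least up to units, since we could then append $(y-c\cdot w)/\delta(c)$ to the list.

As $M$ is countable, there is a sequence $c_n$ with $\delta(c_{n+1})\in\mathfrak m\,\delta(c_n)$ whose sizes eventually fall below every $\delta(c)$. By (5.1), $\|c_l-c_{n+1}\|_\infty\le\delta(c_n)$ for $l>n$. Saturation gives $c_\infty\in R^{m+1}$ with $\|c_\infty-c_{n+1}\|_\infty\le\delta(c_n)$ for all $n$. Therefore
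$$|(y-c_\infty\cdot w)(q)|<|(y-c\cdot w)(q)|\qquad(c\in M^{m+1}).$$
Replacing the $y$-coordinate of $q$ by $c_\infty\cdot w(q)$ thus stays inside $[q]_{B_0}$. By (T2), $y-c_\infty\cdot w$ crosses $S$. In both cases, $B_0$ contains a functional crossing $S$.

*Residues.* Suppose that, on a positive set, the residues of $w(q)$ modulo $\mathfrak m$ have transcendence degree less than $k$ over the residue field of $M\cap\mathcal O$. Choose coordinates of $w(q)$ whose residues form a transcendence basis, adjoin them to $M$, and take the real closure in $R$. Its residue field is real closed and therefore contains all the residues of $w(q)$.

Hence $w(q)$ is congruent modulo $\mathfrak m$ to a point of an $M$-definable set $X$ of dimension less than $k$. By (5.1), that point lies in $[q]_W$. One set $X$ works on a positive subset, because $M$ is countable. By (T2), $X$ or $X\times R$ then contradicts Lemma 5.4.

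We can therefore choose $k$ coordinates $u$ from $w$ whose residues are algebraically independent on a positive set. Part (a) follows from Lemma 5.3(c).

For (b), let $Y$ be $M$-definable and contain $u(q)$. Its boundary lies in the zero set of an $M$-polynomial whose largest coefficient has absolute value one. This polynomial takes unit values on the convex set $u(q)+\mathfrak m^k$, so that set lies in $Y$. Intersect $Y$ with an $M$-box that has vertices in $\mathcal O^k$ and contains $u(q)+[-1,1]^k$. The supremum of the side lengths of cubes in the intersection belongs to $M\cap\mathcal O$ and exceeds every element of $\mathfrak m$. An $M$-cube with half this side length is fat. ∎

### 5.3 Tangent Hyperplanes and the Proof of Proposition 5.1

Suppose that every nonzero member of a pencil $\Lambda$ crosses the same positive set.

**Step 1: One ring for the whole pencil.** We find a block $(S,B,g)$, with ring $\mathcal O$, on which every nonzero $h\in\Lambda$ is $\mathcal O$-stable.

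Take a block $(S_1,B_1,g_1)$ of some $h_1\in\Lambda$, with ring $\mathcal O_1$. If it does not work, there are $h_2\in\Lambda$, a monomial $\omega$, and $t\in\mathcal O_1$ such that $\omega$ is small for $h_2$ and $t\omega$ is not on a positive subset of $S_1$. Take a block $(S_2,B_2,g_2)$ of $h_2$ inside that subset. Its ring $\mathcal O_2$ omits $t$, so $\mathcal O_2\subsetneq\mathcal O_1$. The functionals $h_1,h_2$ are independent, and both are $\mathcal O_2$-stable on $S_2$.

By Lemma 5.3(a), $B_1\cap B_2$ contains a nonzero $M$-functional $y$. Its two groups $I_y^{(1)},I_y^{(2)}$ have different rings. Hence $t_1I_y^{(1)}\ne t_2I_y^{(2)}$ whenever $t_1t_2\ne0$. Choose $\theta>0$ in exactly one of these groups. Then $\theta|y|$ is small for one summand of $t_1h_1+t_2h_2$ and, by Lemma 4.2(b), bounds the other. By (T3), the sum is $\mathcal O_2$-stable. Thus the second block works.

Apply Lemma 5.5 to the chosen block, and work in the chart $y_0=1$. Stability, Lemma 5.5(a), and (T3) give the following correction principle.

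- **(T4)** Let $h\in\Lambda$, and let $\xi$ be an affine function of $u_1,\dots,u_k$ with coefficients in $\theta\mathcal O$. Then $h-\xi$ crosses almost every type in $S$ at which $\theta y_0$ is small for $h$.

**Step 2: Smallness is constant.** For $h\in\Lambda\setminus\{0\}$ and $\theta>0$, we claim that $\theta y_0$ is small for $h$ either almost everywhere or almost nowhere on $S$.

Otherwise, Lemma 4.2(b) and (T1) give an $M$-simplex around a point of $S$ on which $|h|\le\theta y_0$. Its image under $u$ contains a fat cube. Choose $M$-points $o_0,\dots,o_k$ of the simplex above one vertex of the cube and its $k$ neighbors. The affine function $\xi$ of $u$ that agrees with $h$ at these points has coefficients in $\theta\mathcal O$. By (T4), $h-\xi$ crosses a positive set. But it lies in an $M$-subspace of dimension $D-(k+1)\le k$, contradicting Proposition 4.1(c).

**Step 3: A hypersurface through typical points.** Extend $u_1,\dots,u_k$ to affine $M$-coordinates $u_1,\dots,u_d$. Say that $Z\subset R^j$ *passes through* $q$ if it meets every $M$-definable set containing $(u_1,\dots,u_j)(q)$.

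Let $\theta$ be a median of $|g(q)|$ on $S$. By Lemmas 4.2(b) and 5.3(b), $\theta\in I_{y_0}$. The slab $|g|\le\theta$ therefore contains half of $S$ and no $M$-point. Every connected $M$-cell containing a point of the slab meets its boundary. Hence the hypersurface $|g|=\theta$ passes through all points of a positive set.

Choose the least $j$ for which some semialgebraic $Z\subset R^j$ with $\dim Z<j$ passes through all points of a positive subset of $S$. Proposition 4.1(b) gives $j>k$. Applying minimality to the boundary of a semialgebraic set $Y\subseteq R^{j-1}$ yields:

- **(T5)** For almost every $q\in S$, some $M$-cell containing $(u_1,\dots,u_{j-1})(q)$ is contained in $Y$ or disjoint from it.

Decompose $Z$ into cells. By minimality, the cells over lower-dimensional subsets of $R^{j-1}$ pass through almost no point. After shrinking $S$, we may therefore assume that $Z$ is the graph of a $C^1$ function $T$ on an open cell. Put
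$$\Sigma=\{x\in R^d:\ u_j=T(u_1,\dots,u_{j-1})\}.$$
This hypersurface passes through every $q\in S$. By saturation, there is an internal choice of points $x_q\in\Sigma$ such that $x_q$ belongs to every $M$-definable set containing $q$. In particular, $x_q\in[q]$.

**Step 4: Bounding the pencil on the hypersurface.** Let $E$ consist of the functionals $h\in\Lambda$ for which
$$\max\{|h(q)|,|h(x_q)|\}\le1$$
holds for at least two thirds of $S$. Since $P$ is generic, $E$ is a hyperfinite union of bounded closed polygons around the origin. As in Auerbach's lemma, choose $e_1,e_2\in E$ with largest absolute determinant.

If $h=t_1e_1+t_2e_2$ and $\max\{|t_1|,|t_2|\}=1$, then $2h\notin E$. So $h$ is not infinitesimal on the types of a positive set. Lemma 4.2(b) and Step 2 imply that
$$y_0\text{ is small for every such $h$, almost everywhere on }S.\tag{5.2}$$

For at least a third of $S$, the point $x_q$ belongs to $\Sigma'=\Sigma\cap\{|e_1|\le1,\ |e_2|\le1\}$. The boundary of $\Sigma'$ relative to $\Sigma$ has dimension at most $d-2$. By Proposition 4.1(b), almost every such $q$ lies in a bounded open cylindrical $C^1$ cell $\Omega$, defined over $M$, that avoids this boundary.

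Let $Y\subset R^{j-1}$ be the set over which the graph of $T$ lies in the projection of $\Omega$ to $R^j$. It contains the projection of $x_q$. By (T5), we may restrict $\Omega$ to its part over an open $M$-cell contained in $Y$. Then $\Sigma\cap\Omega$ is a cell and is semialgebraically connected. It contains $x_q$ and avoids the boundary of $\Sigma'$, so
$$|e_1|\le1,\quad |e_2|\le1\qquad\text{throughout }\Sigma\cap\Omega.\tag{5.3}$$

**Step 5: A tangent functional.** The projection of $\Omega$ to $R^k$ contains a fat cube $Q$. Define $\Psi(b,t)\in\Omega$ by giving it first $k$ coordinates $b$ and $j$-th coordinate $t$, and choosing every other coordinate successively as the midpoint of its allowed interval. This map is $M$-definable and $C^1$. Let $t(b)$ be the value for which $\Psi(b,t(b))\in\Sigma$. By (5.3), the $C^1$ semialgebraic functions
$$G_i(b)=e_i\bigl(\Psi(b,t(b))\bigr)\qquad(i=1,2)$$
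have absolute value at most one on $Q$.

There is an $M$-point $b\in Q$ at which all partial derivatives of $G_1,G_2$ belong to $\mathcal O$. To see this, rescale $Q$ to the unit cube and consider the grid of mesh $1/n$. On an axis-parallel line, the set where the corresponding derivative exceeds $2n$ in absolute value is a union of intervals whose number is bounded independently of $n$. Each has length at most $1/n$, because $|G_i|\le1$. Thus only $O(n^{k-1})$ grid points are bad. A sufficiently large standard $n$ leaves a good one.

Put $t=t(b)$, and evaluate $x=\Psi$, $v_l=\partial\Psi/\partial b_l$, and $v=\partial\Psi/\partial t$ at $(b,t)$. Viewed in $R^D$, these $k+2$ vectors are independent, and their entries are algebraic over $M(t)$. Choose $h$ normalized as in (5.2) with $h(v)=0$. Then $|h(x)|\le2$, and the chain rule gives $h(v_l)\in\mathcal O$. Consequently
$$\xi=h(x)y_0+\sum_{l=1}^k h(v_l)(u_l-b_ly_0)$$
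has coefficients in $\mathcal O$. By (5.2) and (T4), $h-\xi$ is nonzero and crosses $S$.

On the other hand, $h-\xi$ annihilates $x,v_1,\dots,v_k,v$. Its coefficient ratios therefore have transcendence degree at most
$$1+\bigl(D-(k+2)-1\bigr)=d-k-1\le k$$
over $M$. This contradicts Proposition 4.1(c). ∎

### 5.4 Two Norms and the Proof of Proposition 5.2

Suppose that such sets and functionals exist. Shrink $S_i$ so that it lies in one $M$-simplex on which $h_i$ has constant sign. There $|h_i|$ is a sum of at most $D$ monomials. After shrinking again, one of them, say $\omega_i=\theta_i|y_i|$, satisfies
$$\omega_i\le|h_i|\le D\omega_i$$
on every type in $S_i$. At a zero of $h_1+h_2$ on such a type, we have $|h_{3-i}|\ge\omega_i$. By Lemma 4.2(b), $\omega_i$ is small for $h_{3-i}$ on $S_i$.

By (T1) and Lemma 4.2(a), a positive subset of $S_i$ lies in an $M$-simplex $\tau_i$ on which $|h_i|\le D\omega_i$ and whose section by $|y_i|=1$ is bounded. Let $N_i(h)$ be the Euclidean norm of the values of $h$ at the vertices of this section. Then $N_i(h_i)=O_d(\theta_i)$.

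The positive definite forms $N_1^2,N_2^2$ have a common orthogonal basis over $M$. Splitting this basis gives a decomposition into $M$-subspaces $V_1\oplus V_2$, orthogonal for both forms, such that
$$N_i/\theta_i\le N_{3-i}/\theta_{3-i}\quad\text{on }V_i.$$
By symmetry, assume $\dim V_1\le D/2$. Write $h_1=g+\xi$ with $g\in V_1$ and $\xi\in V_2$. Then
$$N_2(\xi)/\theta_2\le N_1(\xi)/\theta_1\le N_1(h_1)/\theta_1=O_d(1).$$
Thus $|\xi|=O_d(\omega_2)$ on $\tau_2$. By (T3), $g$ crosses a positive set. Since $\dim V_1\le k+1$, this contradicts Proposition 4.1(c). ∎

## 6 Ladders and the Main Theorem

### 6.1 Ladders with One Hidden Coordinate

Fix a sufficiently large standard integer $K=K(d)$.

**Definition 6.1** (Ladders). A *ladder* consists of a basis of functionals $x_0,\dots,x_d$ and a finite sequence of positive internal sets $S_i$, called *rungs*. All $x_l$ are positive on the rungs, and the ratios $r_l=x_l/x_{l-1}$ satisfy
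$$r_l(q')\ge K\,r_l(q)\qquad(1\le l\le d,\ q\in S_i,\ q'\in S_{i'},\ i<i').$$
Coordinate $l$ is *known* if, after rescaling $x_l$ by a positive number, some $M$-functional $y_l$ satisfies $y_l\le x_l\le3Dy_l$ on all rungs.

These properties survive deleting rungs and shrinking the remaining ones.

**Lemma 6.2.** *There are ladders of every standard length $L$.*

*Proof.* Consider a long finite generic sequence. By Ramsey's theorem, it has a long subsequence whose increasing $D$-tuples all have determinants of one sign, which we absorb into the determinant. For $1\le l\le d$ and an increasing tuple
$$(p_1,\dots,p_l,\ q,\ q',\ p'_l,\dots,p'_d),$$
put $\langle s,s'\rangle=\det(p_1,\dots,p_{l-1},s,s',p'_{l+1},\dots,p'_d)$. Color the tuple according to whether
$$\frac{\langle p_l,q'\rangle\langle q,p'_l\rangle}{\langle p_l,q\rangle\langle q',p'_l\rangle}\ge K,\tag{6.1}$$
and pass to a subsequence that is homogeneous for every $l$.

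Inequality (6.1) holds throughout this subsequence. Indeed, fix the $d-1$ outer points at its ends. For the points between them, we can write $\langle s,s'\rangle=c_sc_{s'}(t_{s'}-t_s)$ with $c_s>0$ and $t_s$ increasing. The left side of (6.1) becomes
$$\frac{t_{q'}-t_{p_l}}{t_q-t_{p_l}}\cdot\frac{t_{p'_l}-t_q}{t_{p'_l}-t_{q'}},$$
a product of two factors greater than one. The shortest of $2K+3$ consecutive gaps has at least $K+1$ gaps on one side. Using it as the first or last gap of the quadruple makes one factor at least $K$. So (6.1) holds for one tuple, and hence for all.

Now take an increasing tuple $(p_1,\dots,p_d,q_1,\dots,q_{2L+1},p'_1,\dots,p'_d)$ from the subsequence, and define
$$x_l(q)=\det(p_1,\dots,p_l,q,p'_{l+1},\dots,p'_d).$$
These functionals form a basis, as their vanishing pattern on the $p_i$ is triangular. They are positive at every $q_i$, and $r_l(q_{i+1})\ge Kr_l(q_i)$ by (6.1).

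Every sufficiently long sequence contains such a tuple. By averaging, a positive standard proportion of the tuples from $A$ therefore have these properties. Fix all entries except $q_2,q_4,\dots,q_{2L}$ so that a positive proportion of completions remains. The sets of values taken by these $L$ entries in valid completions are the required rungs. ∎

**Lemma 6.3.** *There are ladders of every standard length in which all but at most one coordinate are known.*

*Proof.* It suffices to prove the following and apply it at most $d$ times. Given $L$ and $l<l'$, every sufficiently long ladder can be shrunk to one of length $L$ in which $l$ or $l'$ is known.

Let $\Lambda$ be the span of $x_l,x_{l'}$. Call a rung *bad* for a nonzero $h\in\Lambda$ if $h$ crosses no type in some positive subset of that rung. Put $b=2DL$.

*Some functional has more than $b$ bad rungs.* Suppose not. By Proposition 5.1, each rung $i$ is bad for some $h_i\in\Lambda$. Choose $2b+2$ rungs that are not bad for $x_l$. A directed graph on these rungs with outdegrees at most $b$ has a nonadjacent pair. Hence there are two of them, $i$ and $i'$, neither of which is bad for the other's functional. The functionals $h_i,h_{i'},x_l$ are pairwise nonproportional, so we may rescale to have $h_i+h_{i'}=x_l$. This contradicts Proposition 5.2.

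*Such a functional makes a coordinate known.* Let $h=tx_l+t'x_{l'}$ have more than $b$ bad rungs. On each rung, with at most one exception, one summand is everywhere at least twice the other in absolute value. So the same summand dominates on $DL$ bad rungs. Say it is $tx_l$, and change the sign of $h$ to make $t>0$. Then $tx_l/2\le h\le3tx_l/2$ on these rungs.

By (T1), each of them can be shrunk into an $M$-simplex on which $h>0$. The cone of functionals nonnegative on all these simplices is generated by finitely many $M$-functionals. By Carathéodory's theorem, $h$ is a nonnegative combination of at most $D$ generators. After shrinking again, the same term $cy$ satisfies $h/D\le cy\le h$ on $L$ rungs. There $y\le(3t/2c)x_l\le3Dy$, so coordinate $l$ is known. ∎

### 6.2 Constructing a Rule and the Proof of Proposition 3.3

Take a ladder with rungs $S_0,\dots,S_{20D}$ in which all coordinates other than $m$ are known, and rescale the known coordinates as in Definition 6.1. We construct a good rule over $M$, contradicting Proposition 4.1(a). The symbols $\lesssim$ and $\asymp$ below hide factors depending on $d$ but not on $K$.

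Let $Q_i\supseteq S_i$ be defined by $x_0>0$, by the inequalities $y_l\le x_l\le3Dy_l$ for $l\ne m$, and by requiring each $r_l$ to lie between its extremes on $S_i$. This uses at most $5D$ linear inequalities. Write $r_l[i]$ for the value of $r_l$ at a fixed point of $S_i$.

For known coordinates $l<l'$, the functionals $y_l,y_{l'}$ are independent because $K$ is large. Lemma 4.2(a) gives a number
$$\kappa(l,l',i)\in M_{>0}$$
between the extremes of $y_{l'}/y_l$ on $S_i$.

**Groups.** If $m\in\{0,d\}$, pair coordinate $m$ with its only neighbor. Otherwise, put $\kappa^*=\kappa(m-1,m+1,20m+10)$ and distinguish two cases.

- *Left case:* $\kappa^*\le r_m[20m-1]\,r_{m+1}[20m+21]$. Pair $m$ with $m-1$.
- *Right case:* this inequality fails. Pair $m$ with $m+1$.

Split the coordinates on each side of this pair into consecutive pairs and at most one singleton. The total number of groups is at most $1+\lfloor(d+1)/2\rfloor=a$. A pair $\{l-1,l\}$ receives an input point from $Q_{20l}$. A singleton $\{l\}$ receives one from $Q_{20l+10}$.

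**Weights.** Suppose that consecutive groups, with points $s,s'$ and weights $\lambda,\lambda'$, meet between coordinates $l-1$ and $l$. If neither coordinate is $m$, impose
$$\lambda'y_l(s')=\kappa(l-1,l,20l)\,\lambda y_{l-1}(s).$$
At the remaining boundary, if there is one, impose
$$\lambda'y_{m+1}(s')=\kappa^*\lambda y_{m-1}(s).$$
These equations define a rule over $M$.

**Locating the output.** Fix any admissible input. Let $\zeta_l=\lambda x_l(s)$, where $s,\lambda$ belong to the group containing $l$, and put $\gamma_l=\zeta_l/\zeta_{l-1}$. We claim that
$$r_l[i_l]\lesssim\gamma_l\lesssim r_l[i'_l],\tag{6.2}$$
where the *window* $[i_l,i'_l]$ is $[20l-1,20l+1]$, with at most one exception. For a pair or an ordinary boundary, this follows directly from the definitions.

In the left case, the exception is $\gamma_{m+1}\asymp\kappa^*/r_m(s)$, with $s\in Q_{20m}$. The case inequality gives $\gamma_{m+1}\lesssim r_{m+1}[20m+21]$. Since $\kappa^*\gtrsim r_m[20m+9]\,r_{m+1}[20m+9]$, we also have $\gamma_{m+1}\gtrsim r_{m+1}[20m+9]$. Its window is therefore $[20m+9,20m+21]$.

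In the right case, the exception is $\gamma_m\asymp\kappa^*/r_{m+1}(s')$, with $s'\in Q_{20m+20}$. The reversed case inequality gives $\gamma_m\gtrsim r_m[20m-1]$. Since $\kappa^*\lesssim r_m[20m+11]\,r_{m+1}[20m+11]$, we also have $\gamma_m\lesssim r_m[20m+11]$. Its window is $[20m-1,20m+11]$.

The windows are disjoint and increasing, with rungs between any two consecutive ones. The point $s$ of a group with coordinates $l_1,\dots,l_2$ comes from a rung after all windows with $l\le l_1$ and before all windows with $l>l_2$. For large $K$, (6.2) gives $r_l(s)\ge\gamma_l$ in the first range and $r_l(s)\le\gamma_l$ in the second. Hence $\lambda x_l(s)\le\zeta_l$ for every $l$. The weighted sum $z$ of the input points thus satisfies
$$\zeta_l\le x_l(z)\le a\zeta_l,\qquad r_l(z)\asymp\gamma_l.$$

**Containment.** For $0\le l\le d$, choose $p_l\in A$ from a rung after the first $l$ windows and before the others. By (6.2),
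$$r_j(p_l)\gtrsim Kr_j(z)\quad(j\le l),\qquad r_j(p_l)\lesssim r_j(z)/K\quad(j>l).$$
Rescale the coordinates so that $z=(1,\dots,1)$, and then rescale $p_l$ to have $l$-th coordinate one. Every other coordinate of $p_l$ is $O_d(1/K)$. The matrix with columns $p_l$ is therefore close to the identity, and $z$ is a positive combination of its columns. After normalizing the homogenizing coordinate, the output lies in $\operatorname{conv}\{p_0,\dots,p_d\}$.

Each $Q_i$ contains a positive standard fraction of $A$, so the rule is $C$-good for a standard $C$. This contradiction proves Proposition 3.3. ∎

### 6.3 Proof of Theorem 1.1

Let $P\subset\mathbb R^d$ be finite and generic. If $\varepsilon|P|<C$, take $P$ itself as the net. Otherwise, apply Proposition 3.3.

For a rule of length $t$, consider the ranges $Q_1\times\dots\times Q_t$ on $P^t$, where each $Q_i$ is defined by at most $5D$ linear inequalities. They have VC-dimension $O_d(1)$. By the $\varepsilon$-net theorem [HW87], some set of $O_d(\varepsilon^{-a}\log(2/\varepsilon))$ tuples meets every range of relative size at least $(\varepsilon/C)^a$. Take the outputs of each rule on these tuples, whenever they are defined. This gives at most $C_1\varepsilon^{-a}\log(2/\varepsilon)$ points, for a constant $C_1\ge C$. They pierce $\operatorname{conv}A$ for every $A$ with $|A|\ge\varepsilon|P|$ that passes all tests.

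If such a set fails a test $(U,\beta)$, its density in $U$ is at least
$$\varepsilon'=\varepsilon\beta|P|/|U|\ge2^{1/a}\varepsilon.$$
For every test with $U\ne\varnothing$, recursively add a weak $\varepsilon'$-net for $U$, taking the empty net when $\varepsilon'>1$. The cost bound says that $\sum(\varepsilon')^{-a}\le\varepsilon^{-a}/2$. By induction on $\lfloor a\log_2(1/\varepsilon)\rfloor$, the total size is at most
$$\Bigl(C_1\varepsilon^{-a}+2C_1\sum(\varepsilon')^{-a}\Bigr)\log(2/\varepsilon)\le2C_1\varepsilon^{-a}\log(2/\varepsilon).$$
Every point constructed is a convex combination of at most $a$ input points. Section 2.1 removes the genericity assumption. ∎

## 7 Conclusion and Further Directions

We have shown that arbitrary point sets in $\mathbb R^d$ have weak $\varepsilon$-nets with exponent $\lceil d/2\rceil+1$, up to one logarithmic factor.

**Optimal exponents.** Together with [BBZ26], this places the optimal exponent between $\sqrt{d/2}-O(1)$ and $\lceil d/2\rceil+1$. Whether it grows linearly in $d$ remains open. Our argument meets the threshold $d/2$ twice: in partitions against flats of codimension two, and in the number of points needed to enter the hull of a ladder.

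**Explicit constructions.** A finite version of Section 5 could give explicit constants and an efficient way to find the rules and tests.

## Appendix A Constructing the Limit Counterexample

*Proof of Proposition 4.1.* Below, $r\ge3$ ranges over standard integers. Theorems 2.1 and 2.2 apply to $P$ by transfer.

*The field.* For every $r$, fix an assignment as in Theorem 2.2. Start with the countable real closed field generated by the vertices of all these polytopes. Given the current field, choose the following polynomials of degree at most $r$, for every $r$.

1. For each map $\pi$ as in (b), defined over the current field, apply Theorem 2.1(a) to the points $\pi(q)$.
2. For each map $H$ from $R^j$ to functionals that is definable over the current field, with $1\le j\le k$, proceed as follows. For $q\in P$ and each vertex $v$ of its polytope, the sign of $H(t)(v)$ is locally constant outside a hypersurface whose degree is bounded in terms of $H$. Apply Theorem 2.1(b) to this multiset of hypersurfaces.

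Adjoin all coefficients and take the real closure. Let $M$ be the union of countably many rounds of this construction.

For a cell $\Omega$ of a polynomial in item 2, let $U_\Omega$ consist of the points whose polytope has vertices of both strict signs under $H(t)$ for some $t\in\Omega$. For any such point, either this already happens at one fixed parameter in $\Omega$, or one of its hypersurfaces meets $\Omega$. Hence $|U_\Omega|/|P|=O(1/r)$.

*The points $z_q$.* For each pair $B,\Phi$ in (d), enumerate the nonzero $M$-functionals of $B$. For every standard $n$ and all $q\in P$, require the following. If some $z$ satisfies $y(\Phi(z))y(q)>0$ for the first $n$ functionals $y$, then $z_q$ does too. Also require the collection $(z_q)$ to be internally generic. Finitely many requirements can be met, since they restrict each $z_q$ to a nonempty open set. Saturation gives one internal map satisfying all of them.

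For every $r$, apply Theorem 2.1(a) to these points. The resulting polynomials need not be defined over $M$. For each of their cells $\Omega$, put
$$F_\Omega=\{q:\ z_q\in\Omega,\ \Phi(z_q)\in[q]_B\}.$$
This is a countable intersection of internal sets.

*The tests.* Consider the following countably many sequences of finite test families, each indexed by $r$.

- For each $\pi$ and $e\in\{1,2\}$ with $j<ea$, use $(P\cap\pi^{-1}\Omega,\ r^{e-j}/\ln r)$ for every cell $\Omega$. The total cost is $O(r^{j-ea}\ln^ar)$.
- For each map $q\mapsto z_q$, use the same tests with $j=k$ and $e=1$.
- For each $H$, use $(U_\Omega,1/\ln r)$ for every cell. The total cost is $O(r^{j-a}\ln^ar)$.
- For each $\mu$-null set $F_\Omega$, use $(U,1/\ln r)$, where $U\supseteq F_\Omega$ is internal and $|U|\le|P|/r$.

In each sequence, the cost tends to zero. Retain infinitely many values of $r$ from every sequence, so sparsely that these cost bounds sum to less than $1/2$.

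By the choice of the $P_n$, for any finitely many retained tests, any finitely many $M$-rules, and any standard $C$, some internal set of size at least $C$ passes those tests and has no $C$-good rule among those rules. Saturation gives an infinite internal $A$ that passes all retained tests and satisfies (a).

*Verification.* In (b), take $e=2$ or $e=1$ according to the hypothesis on $Z$. In both cases $j<ea$, since $d<2a$ and $k<a$. By Theorem 2.1(c), $Z$ meets $O(r^{j-e})$ cells. Their preimages have total $\nu$-measure $O(1/\ln r)$ for arbitrarily large $r$. All cells are $M$-definable, and the polynomial zero sets contain only finitely many points $\pi(q)$. This proves (b).

For (c), normalize one coefficient of the functional to one. An $M$-functional crosses no type. Otherwise the functional equals $H(t)$, where $H$ is $M$-definable and $t\in R^j$ is algebraically independent over $M$, with $1\le j\le k$. Thus $t$ lies in a cell $\Omega$ of each polynomial chosen for $H$. The type of a point lies in the cone over the interior of its polytope. Every point whose type is crossed therefore belongs to $U_\Omega$, and $\nu(U_\Omega)\le1/\ln r$ for arbitrarily large $r$.

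For (d), suppose that the displayed set is not $\nu$-null. The cells meeting the boundary of $Y$ account for $\nu$-measure $O(1/\ln r)$, and the zero sets account for measure zero. Hence some cell $\Omega\subseteq Y$ has $\nu(F_\Omega)>0$. The last family of tests forces $\mu(F_\Omega)>0$, as required.

Finally, Theorem 2.2 bounds the measure in (e) by $1/r$ for every $r$. ∎
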